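\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\sE}{{\mathsf E}}
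\newcommand{\bN}{{\mathbf N}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\uo}{\underline{\omega}}

\begin{document}

\title{Bounded Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be an elliptic eigenform of level $N$, let $K$ be an imaginary quadratic field satisfying the Heegner hypothesis, and let $p\nmid N$ be any prime which is not split in $K$. For odd $p$, Andreatta and Iovita interpolated the special values of the twists of $F$ by Hecke characters of $K$, using one locally analytic function for each large enough conductor $p^n$. We construct two bounded measures which interpolate these values for all conductors at once, with purely local $p$-adic periods, and we show that in general one measure cannot suffice. We prove $p$-adic Gross--Zagier and Kronecker limit formulae with no lower bound on the conductor; in particular we recover the logarithm of the Heegner point of conductor one. The two measures also vary in Coleman families.
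\end{abstract}

\tableofcontents

\section{Introduction.}

If a prime $p$ splits in an imaginary quadratic field $K$, the $p$-adic $L$-function of Katz \cite{K2} is a bounded measure. So is its cuspidal counterpart, due to Bertolini, Darmon and Prasanna (see \cite{BDP} and \cite{CH}). One measure controls the twists of all $p$-power conductors, and in weight two its value at the norm character is a multiple of the logarithm of the Heegner point.

Andreatta and Iovita \cite{AI} constructed analogues of these functions for odd primes $p$ which are not split in $K$. They obtain a locally analytic function for each conductor $p^n$, provided that $n$ is large ($n\ge 2$ if $p\ge5$). They prove Gross--Zagier and Kronecker limit formulae for the same conductors.

We show here that bounded measures exist in the non-split case as well, for every $p$ and for all conductors simultaneously, provided that one uses two of them.

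\medskip\noindent{\it Classical $L$-values.}\medskip

Let $F$ be an eigenform, cuspidal or not, of weight $k\ge1$, level $\Gamma_1(N)$ with $N\ge5$, and character $\epsilon$. Let $\fN$ be an ideal with $\cO_K/\fN\cong\Z/N\Z$. Let $p\nmid N$ be inert or ramified in $K$, the prime $2$ being allowed, and let $a_p$ be the $T_p$-eigenvalue of $F$. Fix $d\geq 1$ prime to $Np$.

We consider Hecke characters $\chi$ of infinity type $(k+m,-m)$ and of type $(c,\fN,\epsilon)$ with $c=dp^n$. We take $n\ge0$ minimal and call it the {\it level} of $\chi$. The characters with $m\ge0$ form the set $\Sigma^{(2)}$, and those with $1-k\le m\le-1$ form the set $\Sigma^{(1)}$. Both sets lie in a space $\widehat\Sigma$ of $p$-adic characters. A function on $\widehat\Sigma$ given by a bounded measure is called an {\it Iwasawa function}. The precise definitions are in \S\ref{sec:classical}. For $\chi\in\Sigma^{(2)}$ the numbers to be interpolated are
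\begin{equation}\label{eq:Lalg}
L_\alg(F,\chi):=\sum_{\fa\in\Pic(\cO_c)}\chi(\fa)^{-1}\bN(\fa)^{-m}\,\delta_k^m(F)\bigl(\fa\ast(A_c,t_c,\omega_c)\bigr).
\end{equation}
Here $\delta_k$ is the Shimura--Maass operator, $\bN$ is the norm and $A_c$ has CM by the order $\cO_c$ of conductor $c$. The formulae of Damerell and Waldspurger relate these sums, or their squares, to critical values of complex $L$-functions; see \cite[\S2]{AI}, \cite[\S5]{BDP} and \cite{CST}.

\medskip\noindent{\it Interpolation properties.}

\begin{theorem}\label{thm:main}
There are Iwasawa functions $L_p^\sharp(F,-)$, $L_p^\flat(F,-)$ on $\widehat\Sigma$ and periods $\Omega^\sharp(\chi_p),\Omega^\flat(\chi_p)\in\C_p$ with the following properties. The periods depend on $F$ only through $(k,a_p,\epsilon(p))$, and on $\chi$ only through its component $\chi_p$ at $p$.
\begin{itemize}
\item[a)] For every $\chi\in\Sigma^{(2)}$, of any level $n\ge0$,
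\begin{equation}\label{eq:interp}
w_c\,c^{-m}L_\alg(F,\chi)=\Omega^\sharp(\chi_p)L_p^\sharp(F,\chi)+\Omega^\flat(\chi_p)L_p^\flat(F,\chi),
\end{equation}
where $w_c$ is the order of the kernel of $K_p^\times/\Q_p^\times(\cO_c\otimes\Z_p)^\times\to\Pic(\cO_c)$.
\item[b)] The two periods never vanish simultaneously.
\item[c)] If $p$ is ramified or $a_p\ne0$, the two functions are determined by the equalities \eqref{eq:interp} for the characters of any one level.
\item[d)] If $p$ is inert and $a_p=0$, one can arrange that $\Omega^\flat$ vanishes in even levels and $\Omega^\sharp$ in odd levels. Then any even level determines $L_p^\sharp$ and any odd level determines $L_p^\flat$.
\end{itemize}
\end{theorem}

The functions of \cite{AI}, for all large $n$, are recovered from this one pair by continuity. One would prefer a single measure and a single period, as in the split case. The next result shows that this is impossible.

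\begin{theorem}\label{thm:two}
Assume that $k\ge2$, and that $p$ is ramified or $a_p\neq0$. There is a tame conductor $d$ with the following property. For no $n\geq 0$ do there exist an Iwasawa function $L$ and a function $\Omega$ of $\chi_p$ such that $L_\alg(F,\chi)=\Omega(\chi_p)L(\chi)$ for all $\chi\in\Sigma^{(2)}$ of level $n$.
\end{theorem}

\medskip\noindent{\it Special values at $\chi\in\Sigma^{(1)}$.}\medskip

Let $F$ be a cuspform of weight $k\ge2$, or the Eisenstein series $E_{2,\epsilon}$ with $\epsilon\ne1$. For $\chi\in\Sigma^{(1)}$ let $P(F,\chi)$ be the sum \eqref{eq:Lalg}, the negative power of $\delta_k$ being defined by the Coleman primitive of $F$ (see \S\ref{sec:special}). For a cuspform these are the sums which compute Abel--Jacobi images of generalized Heegner cycles in \cite{BDP} and \cite{AI}. For $E_{2,\epsilon}$ they are logarithms of elliptic units. We write $P'(F,\chi)$ for the same sum formed with $\overline\fN$ and the character $\chi^c(\fa)=\chi(\overline\fa)$.

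\begin{theorem}\label{thm:GZ}
Let $\chi\in\Sigma^{(1)}$ have any level $n\geq 0$. If $F=E_{2,\epsilon}$, assume that $\chi\bN^{-1}$ is non-trivial on $K_p^\times$. Then \eqref{eq:interp} holds with $P(F,\chi)$ in place of $L_\alg(F,\chi)$. Moreover the vector $\bigl(P(F,\chi),P'(F,\chi)\bigr)$ is the image of $\bigl(L_p^\sharp(F,\chi),L_p^\flat(F,\chi)\bigr)$ under an invertible matrix, whose rows are local periods up to non-zero scalars.
\end{theorem}

For the Heegner point of conductor one we compute the periods, and we find an Euler factor of the same shape as in the split case.

\begin{theorem}\label{thm:heegner}
Let $F$ be the newform of an elliptic curve $E/\Q$ with root number $w_E$. Let $p\ge5$ be inert in $K$ and let $d=1$. Let $P_K\in E(K)$ be the Heegner point, and let $\log$ be the logarithm for the differential which pulls back to $F(q)\,dq/q$. The two measures can be chosen integral and such that
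$$L_p^\sharp(F,\bN)=-w_E\,L_p^\flat(F,\bN)=\Bigl(1+w_E\frac{a_p}{p}+\frac1p\Bigr)\log(P_K).$$
\end{theorem}

By \cite{GZ} and \cite{CST}, this value is non-zero exactly when $L'(E/K,1)\ne0$. Finally, Theorem \ref{thm:family} extends the two measures to Coleman families. This gives bounded two-variable functions, again for all conductors.

\medskip\noindent{\it The method.}\medskip

We do not iterate the Gauss--Manin connection $p$-adically. We restrict $F$ to the supersingular residue discs. This gives elements of a purely local module $M$, the module of bounded $T_p$-eigenforms on the Lubin--Tate space. The group $K_p^\times$ acts on $M$, and the key result, Theorem \ref{thm:M}, is that $M[1/p]$ is free of rank two over the local anticyclotomic Iwasawa algebra. The measures are the coordinates of $F$ in a basis. The periods are the CM values of the derivatives of the basis elements.

\medskip\noindent{\it Earlier work.}\medskip

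Kriz \cite{Kr} has another approach to non-split primes, through the perfectoid modular curve. Fan and Wan \cite{FW} extend the construction of \cite{AI} to Shimura curves, to $p=2$ and to general ramification, for forms which are principal series at $p$. Their functions live on a small disc around a given character. For the iteration of the connection see also \cite{GPR}.

The results closest in shape to ours concern self-dual Hecke characters. Bounded $p$-adic $L$-functions for these were built from elliptic units by Rubin \cite{Ru} and Burungale--Kobayashi--Ota \cite{BKO} for $p$ inert, and by Burungale--Kobayashi--Nakamura--Ota for $p$ ramified (see \cite{BKNO}). There too the period depends on $\chi_p$, through a basis of a local Iwasawa module. That method does not apply to a cuspform without CM.

Several ideas below come from elsewhere. The module $M$ is modelled on Coleman's power series \cite{Co1}. The study of $\gamma-1$ on the kernel of $U$ follows the treatment of $\psi=0$ in the theory of $(\varphi,\Gamma)$-modules \cite{CC}. Modular parametrizations are evaluated at quasi-canonical lifts in \cite{BKO}, and modular forms are related to representations of the quaternion algebra through the supersingular locus in \cite{Ho}. The notation $\sharp,\flat$ is taken from \cite{Sp}.

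Our results have the following limits. Apart from the case of Theorem \ref{thm:heegner}, we have no closed formula for the periods. We keep the assumption $p\nmid N$ of \cite{AI}. The Kronecker limit formula omits the characters excluded in Theorem \ref{thm:GZ}. The two-variable functions are constructed only near a classical point of small slope.

\section{Classical $L$-values.}\label{sec:classical}

Fix embeddings of $\overline\Q$ in $\C$ and $\C_p$, so that $K_p:=K\otimes\Q_p\subset\C_p$. Put $\fo_n:=\Z_p+p^n\cO_{K_p}$ and $\Gamma:=K_p^\times/\Q_p^\times$, and let $\Gamma_n\subset\Gamma$ be the image of $\fo_n^\times$. Let $\F=\overline\F_p$. Let $\cO\supset\fo_0$ be the ring of integers of a finite extension of $W(\F)[1/p]$ in $\C_p$, with uniformizer $\varpi$. We enlarge $\cO$ when needed.

\subsection{CM elliptic curves.}

Let $A/\cO$ be an elliptic curve with CM by $\cO_K$, and let $t_A$ be a generator of $A[\fN]$. Let $\omega,\eta$ be an algebraic basis of $\bD:=\mathrm H^1_{\rm dR}(A)[1/p]$, with $\omega$ an invariant differential, such that
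$$z^*\omega=z\omega,\qquad z^*\eta=\bar z\eta\quad(z\in\cO_K),\qquad\langle\omega,\eta\rangle=1.$$
Identify the Tate module of $A$ with $\widehat\cO_K$. Let $A_c$ be the quotient of $A$ by the cyclic group $c^{-1}\cO_c/\cO_K$, let $t_c$ be the image of $t_A$, and let $\omega_c$ be the differential which pulls back to $\omega$. For an ideal $\fa$ prime to $dpN$, the triple $\fa\ast(A_c,t_c,\omega_c)$ is obtained in the same way from the isogeny $A_c\to A_c/A_c[\fa]$.

Put $Y_0:=A[p^\infty]$. This is the Lubin--Tate group of $K_p$, which is unique over $\cO$. Let $\cY=\cY_d$ be the set of isomorphism classes of triples $y=(A',t,i)$, where $A'$ has CM by $\cO_d$, $t$ generates $A'[\fN]$, and $i\colon Y_0\to A'[p^\infty]$ is an $\fo_0$-linear isomorphism. The isogeny $A\to A_d$ gives a base point $y_0$. Let
$$\cG:=K^\times\backslash\mathbb A_{K,f}^\times\big/\{x\in\widehat\cO_d^\times:\ x_p=1,\ x\equiv1\bmod\fN\}.$$
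An id\`ele $x$ acts on $\cY$ by multiplying the Tate module, $t$ and $i$ by $x^{-1}$. This makes $\cY$ a principal homogeneous space under $\cG$, and it extends the action $\ast$ of the ideals.

\subsection{Hecke characters and Iwasawa functions.}

Let $\widehat\Sigma$ be the set of continuous characters $\chi\colon\cG\to\C_p^\times$ such that $\chi(x)=\epsilon(x)^{-1}x_p^{-k}$ for $x\in\widehat\Z^\times$. The restriction $\chi_p$ of $\chi$ to $K_p^\times$ is a continuous character $\psi$ with
\begin{equation}\label{eq:central}
\psi(z)=z^{-k}\quad(z\in\Z_p^\times),\qquad\psi(p)=\epsilon(p).
\end{equation}
We call such a $\psi$ {\it algebraic of type $(m,\nu)$} if
$$\psi(z)=z^{-k-m}\,\bar z^{\,m}\,\nu(z)^{-1}$$
with $m\in\Z$ and $\nu$ locally constant. Then $\nu$ is trivial on $\Z_p^\times$ and $\nu(p)=\epsilon(p)^{-1}p^{-k}$. The {\it level} of $\psi$, or of $\nu$, is the least $n$ such that $\nu$ is trivial on $\fo_n^\times$. Every level occurs.

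If $\chi_p$ is algebraic of level $n$ and $c=dp^n$, then $\chi((\alpha))=\epsilon(\alpha\bmod\fN)\,\alpha^{k+m}\bar\alpha^{-m}$ for all $\alpha\in\cO_c$ prime to $dpN$. So these $\chi$ are the $p$-adic avatars of the Hecke characters of the introduction.

The set $\widehat\Sigma$ is a torsor under the characters of $\cG^-:=\cG/\widehat\Z^\times=\varprojlim_n\Pic(\cO_{dp^n})$. Fix an $\cO$-valued $\chi_0\in\widehat\Sigma$. An {\it Iwasawa function} is a function $\chi\mapsto\int_{\cG^-}\chi\chi_0^{-1}d\mu$ with $\mu\in\cO[[\cG^-]][1/p]$.

Put $\Lambda:=\cO[[\Gamma]]$. For $\psi$ as in \eqref{eq:central} and $\mu\in\Lambda[1/p]$ we write $\psi(\mu):=\int_\Gamma\psi\chi_{0,p}^{-1}d\mu$. The map $z\mapsto\bar z/z$ identifies $\Gamma$ with the group of elements of norm one. Hence $\Gamma=\Delta\times\Gamma'$, with $\Gamma'\cong\Z_p$ and $\Delta$ finite cyclic, of order prime to $p$ if $p\ge5$. The ring $\Lambda[1/p]$ is a product of principal ideal domains, indexed by the characters of $\Delta$. We call them its {\it components}. For a fixed $\nu$, the characters of type $(m,\nu)$ with $m\ge0$ meet every component.

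The map $\Gamma\to\cG^-$ has finite kernel and cokernel. Therefore the characters $\chi_p$, for $\chi\in\widehat\Sigma$, fill a union of components, which we call {\it global}. Let $\cR$ be a set of representatives for the finite group $\cG/\widehat\Z^\times K_p^\times$. The Iwasawa functions are exactly the functions
\begin{equation}\label{eq:iwasawa}
\chi\longmapsto\sum_{g\in\cR}\chi(g)^{-1}\chi_p(\mu_g),\qquad\mu_g\in\Lambda[1/p],
\end{equation}
and one may take the $\mu_g$ to be supported on the global components.

\section{Preliminaries on the Lubin--Tate space.}\label{sec:LT}

\subsection{Modular forms on the supersingular discs.}

Let $\mathbb Y$ be the special fibre of $Y_0$ and let $D:=\mathrm{End}^0(\mathbb Y)\supset K_p$. This is the quaternion division algebra over $\Q_p$. Let $D^1$ be the group of elements of reduced norm one. Fix $\sigma\in D^\times$ with $\sigma z\sigma^{-1}=\bar z$ for $z\in K_p$.

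Let $\cM=\coprod_{i\in\Z}\cM_i$ be the formal scheme over $\cO$ which classifies pairs $x=(Y,\rho)$. Here $Y$ is a $p$-divisible group and $\rho$ is a quasi-isogeny, of height $i$ on $\cM_i$, from $\mathbb Y$ to the special fibre of $Y$. We have $\cM_i\cong\mathrm{Spf}\,\cO[[u]]$. We choose $u$ and a basis $\omega_0$ of the Hodge bundle $\uo$ so that the Hasse invariant is $u\,\omega_0^{p-1}$. The group $D^\times$ acts continuously by $xg=(Y,\rho g)$.

For a finite subgroup $C\subset Y$, with quotient map $\pi_C$, put $x/C:=(Y/C,\pi_C\rho)$. If $\omega_Y$ is a differential on $Y$, then $\omega_{Y/C}$ denotes the differential with $\pi_C^*\omega_{Y/C}=\omega_Y$.

We view a section of $\uo^k$ as a rule $f(x,\omega_Y)$, homogeneous of degree $-k$ in $\omega_Y$, and we put $(gf)(x,\omega_Y):=f(xg,\omega_Y)$. Let $S$ be the module of sections of $\uo^k$ on $\cM$ with $f(xp,\omega_Y)=\epsilon(p)f(x,\omega_Y)$. Restriction to $\cM_0\amalg\cM_1$ gives $S\cong\cO[[u]]^2$, and we give $S$ the $(\varpi,u)$-adic topology. The centre $\Q_p^\times$ acts on $S$ by the character \eqref{eq:central}. So $z\mapsto\chi_{0,p}(z)^{-1}z$ makes $S$ a pseudocompact $\Lambda$-module. Define
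$$(T_pf)(x,\omega_Y):=\frac1p\sum_{|C|=p}f(x/C,\omega_{Y/C}).$$

Over the $p$-adic completion $\cO_{\mathcal E}$ of $\cO[[u]][1/u]$ the group $Y$ is ordinary. Let $C_{\rm can}$ be its canonical subgroup. As in \cite[Ch.~3]{K1} we have the operators $U$ and $V$ given by
$$Uf=\frac1p\sum_{C\ne C_{\rm can}}f(x/C,\omega_{Y/C}),\qquad \epsilon(p)p^k\,Vf=f(x/C_{\rm can},\omega_{Y/C_{\rm can}}).$$
They preserve integrality and commute with $D^\times$. The operator $V$ is an isometry for the norm of $\cO_{\mathcal E}$, and
\begin{equation}\label{eq:TUV}
UV=1,\qquad T_p=U+\epsilon(p)p^{k-1}V.
\end{equation}
In particular $T_p$ preserves $S$. Each of the three operators exchanges the even and the odd discs.

\begin{definition}
We set $M:=\{f\in S:\ T_pf=a_pf\}$.
\end{definition}

The module $M$ is closed in $S$ and stable under $D^\times$. It depends on $F$ only through $(k,a_p,\epsilon(p))$.

\subsection{Expansions at CM points.}

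We use the period map of Gross and Hopkins \cite{GH}. On the generic fibre of $\cM$, the map $\rho^*$ identifies the de Rham cohomology of $Y$ with the constant bundle $\bD$, compatibly with connections and isogenies. An element $g\in D^\times$ acts on $\bD$ with determinant $\Nrd(g)$, and the Lie algebra of $D^1$ spans $\mathfrak{sl}(\bD)$. The map which sends $x$ to the line spanned by $\rho^*\omega_Y$ is \'etale.

A lattice $\fL$ in $K_p=V_p(Y_0)$ defines a group quasi-isogenous to $Y_0$, hence a point $x_\fL$ of $\cM$ whose period is the line spanned by $\omega$. Every $\cM_i$ contains such points, and $x_\fL z=x_{z^{-1}\fL}$ for $z\in K_p^\times$. We put
$$\fL_n:=p^{-n}\fo_n,\qquad\text{so that }x_{\fL_n}\in\cM_n .$$
For small $b$ there is a unique pair $(x,\omega_Y)$ with $x$ near $x_\fL$ and $\rho^*\omega_Y=\omega+b\eta$. The value of a section $f$ at this pair is a power series $f_\fL(b)\in\C_p[[b]]$ with positive radius of convergence. It is zero only if $f$ vanishes on the disc containing $x_\fL$. For $f\in M[1/p]$ and $z\in K_p^\times$ the definitions give
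\begin{gather}
\sum_{[\fL':\fL]=p}f_{\fL'}=p\,a_pf_\fL,\qquad f_{p^{-1}\fL}=\epsilon(p)p^kf_\fL,\label{eq:tree}\\
(zf)_\fL(b)=z^{-k}f_{z^{-1}\fL}(b\bar z/z).\label{eq:torus}
\end{gather}

Let $y=(A',t,i)\in\cY$. By the Serre--Tate theorem a point $(Y,\rho)$ of $\cM$ determines an elliptic curve with $p$-divisible group $Y$. Its special fibre receives a $p$-power quasi-isogeny from that of $A'$ which induces $\rho\, i^{-1}$, and this carries $t$ to a level structure. We obtain a map from $\cM$ to the modular curve, the {\it chart} of $y$. It identifies each $\cM_i$ with a supersingular residue disc. Let $F_y$ be the pull-back of $F$.

\begin{lemma}\label{lemma:Fy}
a) The section $F_y$ lies in $M[1/p]$ and is non-zero on every $\cM_i$. We have $F_{zy}=zF_y$ for $z\in K_p^\times$, and $F_{xy}=\epsilon(x)^{-1}x_p^{-k}F_y$ for $x\in\widehat\Z^\times$.

b) For $c=dp^n$ and $m\ge0$,
\begin{equation}\label{eq:delta}
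\delta_k^m(F)\bigl(\fa\ast(A_c,t_c,\omega_c)\bigr)=\bigl(c\,\bN(\fa)\bigr)^m\,(F_{\fa y_0})_{\fL_n}^{(m)}(0).
\end{equation}
\end{lemma}

\begin{proof}
Part a) follows from the definitions. For b), let $\omega_1$ be the given differential on $\fa\ast A_c$, and let $\eta_1$ be the CM eigenvector with $\langle\omega_1,\eta_1\rangle=1$. Extend both horizontally. The Hodge line is spanned by $\omega'=\omega_1+b_1\eta_1$ for a local parameter $b_1$, and the Kodaira--Spencer map sends $\omega'^2$ to $\langle\omega',\nabla\omega'\rangle=db_1$. Hence the connection, followed by the inverse of this map, acts by
$$h\,\omega'^{\,a}\eta_1^{\,l}\longmapsto\frac{dh}{db_1}\,\omega'^{\,a+2}\eta_1^{\,l}+a\,h\,\omega'^{\,a+1}\eta_1^{\,l+1}.$$
The value of $\delta_k^m(F)$ is obtained by iterating this $m$ times and reducing modulo $\eta_1$ \cite[\S1]{BDP}. So it is the $m$-th derivative at $0$ of $F/\omega'^k$ with respect to $b_1$. The isogeny $A\to\fa\ast A_c$ has degree $c\,\bN(\fa)$ and pulls $\omega_1$ back to $\omega$. It therefore pulls $\eta_1$ back to $c\,\bN(\fa)\eta$, so that $b=c\,\bN(\fa)\,b_1$.
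\end{proof}

\section{Bounded eigenforms. The module $M$.}\label{sec:M}

The goal of this section is the following result.

\begin{theorem}\label{thm:M}
a) The cokernel of $T_p-a_p$ on $S$ is a finitely generated $\cO$-module.

b) The $\Lambda$-module $M$ is finitely generated, and $M[1/p]$ is free of rank two over $\Lambda[1/p]$.

c) If $p\ge5$ and $p-1$ does not divide $k$, then $M$ is free over $\Lambda$.
\end{theorem}

\subsection{The kernel of $U$ in characteristic $p$.}

Put $\overline S:=S/\varpi S$ and $W:=\overline S[1/u]$. On each $\cM_i$ let $\bE:=\F((\tau))$ with $\tau^{p-1}=u$, and let $\omega_{\rm can}:=\tau\omega_0$, a $(p-1)$-th root of the Hasse invariant. A chart identifies $\bE$ with the completed function field of the Igusa curve at a supersingular point (see \cite{Gr1}). The group $\cO_D^\times$ acts on $\bE$, fixing $\omega_{\rm can}$.

Division by $\omega_{\rm can}^k$ identifies $W$ with an eigenspace of $\mathrm{Gal}(\bE/\F((u)))$ in $\bE\times\bE$. It is compatible with $U$ and $V$, because $\omega_{\rm can}$ has $q$-expansion $1$. Let $v$ be the $\tau$-adic valuation; on $W$ we take the minimum over the two factors. Then $\overline S=\{f\in W:v(f)\ge-k\}$. In particular $W^+:=\{f\in W:v(f)>0\}$ has finite codimension in $\overline S$.

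Let $\theta=q\,d/dq$ be the derivation dual to the Kodaira--Spencer image of $\omega_{\rm can}^2$. It depends on the polarization, so an element of $\cO_D^\times$ multiplies it by a scalar in $\F_p^\times$.

\begin{lemma}\label{lemma:igusa}
We have $v(Vf)=p\,v(f)$. There is an element $Q\in\bE$ with $\theta Q=Q$ and $v(Q-1)=p+1$. The kernel of $U$ on $\bE$ is $\bigoplus_{j=1}^{p-1}Q^j\bE^p$, and $Q^j\bE^p$ is the $j$-eigenspace of $\theta$.
\end{lemma}

\begin{proof}
On $q$-expansions one sees that $V$ is the $\F$-linear Frobenius, that $\theta^p=\theta$, and that $VU=1-\theta^{p-1}$. These statements hold on the Igusa curve, hence on $\bE$ by continuity. So the eigenspaces of $\theta$ form a non-trivial grading of the field $\bE$ by $\F_p$. The part of degree zero is $\bE^p$, and $\ker U$ is the sum of the other parts. Choose $Q\ne0$ of degree one. Then $dQ/Q$ is the image of $\omega_{\rm can}^2$. This is a unit times $\tau^2du$, hence a unit times $\tau^pd\tau$. After multiplying $Q$ by a $p$-th power we therefore have $v(Q-1)=p+1$.
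\end{proof}

Write $\fo_0=\Z_p[\vartheta]$, with $\vartheta$ a uniformizer if $p$ is ramified. Fix $s\ge2$ with $\Gamma_s\subset\Gamma'$. Then $\gamma:=1+p^s\vartheta$ is a topological generator of $\Gamma_s$. Put $X:=\gamma-1\in\cO[[\Gamma_s]]$ and
$$h:=[\Gamma:\Gamma_s]=\begin{cases}(p+1)p^{s-1}&\text{if $p$ is inert,}\\ 2p^s&\text{if $p$ is ramified.}\end{cases}$$
Since $\gamma$ lies in a pro-$p$ group, it commutes with $\theta$, and $\chi_{0,p}(\gamma)\equiv1\bmod\varpi$.

We need the following theorem of Keating \cite{Ke}; see also \cite{Vo}. Let $\Pi$ be a uniformizer of $D$, and let $g$ lie in $\Z_p+\Pi^l\cO_D$ but not in $\Z_p+\Pi^{l+1}\cO_D$. Then the locus in $\mathrm{Spf}\,\F[[u]]$ to which the endomorphism $g$ lifts has length
$$1+(p+1)\frac{p^{a}-1}{p-1}\ \text{ if }l=2a,\qquad 2\,\frac{p^{a+1}-1}{p-1}\ \text{ if }l=2a+1.$$
For a unit $g$ this locus is the fixed locus of $g$. In particular a non-central unit acts non-trivially on $\F[[u]]$.

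\begin{lemma}\label{lemma:gamma}
For $1\le j\le p-1$, the operator $X$ is bijective on $Q^j\bE^p$ and raises valuations by exactly $ph$.
\end{lemma}

\begin{proof}
For $\gamma$, and for its conjugates in $D^\times$, we have $l=2s$ if $p$ is inert and $l=2s+1$ if $p$ is ramified. In both cases Keating's formula gives
$$\iota:=v(\gamma\tau/\tau-1)=v(\gamma u/u-1)=ph-p-1 .$$
It follows that $v(\gamma g/g-1)\ge\iota$ for all $g\in\bE^\times$. As $v(Q-1)=p+1$ is prime to $p$, we also get $v(\gamma Q/Q-1)=\iota+p+1=ph$. Since $s\ge2$ we have $p\iota>ph$. So for $f=Q^jg^p\ne0$ the element
$$\gamma f/f-1=(\gamma Q/Q)^j(\gamma g/g)^p-1$$
has valuation exactly $ph$. The valuations on $Q^j\bE^p$ are the multiples of $p$, and the graded pieces have dimension one over $\F$. Bijectivity follows by completeness.
\end{proof}

\begin{proposition}\label{prop:kerU}
The module $W^{U=0}$ is free of rank $2h/|\Delta|$ over $\F((X))[\Delta]$, and $(W^+)^{U=0}$ is an $\F[[X]]$-lattice in it.
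\end{proposition}

\begin{proof}
On each of the two factors of $W$, the map $VU$ is an $\F((u^p))$-linear projector of rank one. So $W^{U=0}$ has dimension $2(p-1)$ over $\F((u^p))$. Let $P\subset W^{U=0}$ consist of the elements all of whose $\theta$-eigencomponents have valuation $\ge0$. It is an $\F[[u^p]]$-lattice, stable under $\Gamma$ and commensurable with $(W^+)^{U=0}$. Lemma \ref{lemma:gamma} gives
\begin{equation}\label{eq:shift}
X^{p-1}(u^{pl}P)=u^{p(l+h)}P\qquad(l\in\Z).
\end{equation}
Hence $P$ is free of rank $2h$ over $\F[[X]]$, and $W^{U=0}=P[1/X]$. It remains to show that this module is projective over $\F((X))[\Delta]$ and that its Brauer character vanishes away from $1$.

The group $\Delta$ acts on $\F((u))\times\F((u))$, and the stabilizer of a factor acts faithfully on it. So this ring contains an element of trace one. The action on $W$ is semilinear, hence $W$ is cohomologically trivial. The same holds for its direct summand $W^{U=0}$, which is therefore projective.

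Let $g\in\Delta$ be non-trivial and of order prime to $p$. If $g$ exchanges the two factors, its Brauer character is zero. Otherwise we work on one factor. Choose a uniformizer $u_1$ with $gu_1=\zeta u_1$. Then $\zeta\ne1$, and we identify $\zeta$ with its Teichm\"uller lift. Let $t$ be the Brauer character of $g$ on $P/u^pP$. On $u^{pl}P/u^{p(l+1)}P$ it is $\zeta^{pl}t$. By \eqref{eq:shift} the pieces with $l=0$ and $l=h$ are isomorphic, so $t(\zeta^{ph}-1)=0$. The Brauer character of $g$ on $P/X^{p-1}P$ is therefore
$$t\,\frac{\zeta^{ph}-1}{\zeta^p-1}=0 .$$
This is $p-1$ times its Brauer character on $P[1/X]$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:M}.}

Let $\Theta$ be the reduction of $T_p-a_p$ modulo $\varpi$. By \eqref{eq:TUV},
\begin{equation}\label{eq:Theta}
\Theta=U\circ\Psi,\qquad\Psi:=1-a_pV+\epsilon(p)p^{k-1}V^2 .
\end{equation}
By Lemma \ref{lemma:igusa}, $V$ is topologically nilpotent on $W^+$. So $\Psi$ is a $\Gamma$-equivariant automorphism of $W^+$.

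a) We have $\Theta(W^+)=U(W^+)\supset UV(W^+)=W^+$. Thus $\Theta$ has finite dimensional cokernel on $\overline S$. The claim follows because $S$ is $\varpi$-adically complete.

b) By a) and the snake lemma, $M/\varpi M$ has finite codimension in $\ker(\Theta|\overline S)$. So does $\ker(\Theta|W^+)$, and $\Psi$ maps this module isomorphically onto $(W^+)^{U=0}$. By Proposition \ref{prop:kerU}, $M/\varpi M$ is finitely generated over $\F[[X]]$, and $(M/\varpi M)[1/X]\cong W^{U=0}$. The topological Nakayama lemma shows that $M$ is finitely generated over $\cO[[X]]$.

Localize at the prime $(\varpi)$ of $\cO[[X]]$. As $M$ has no $\varpi$-torsion, a basis of $W^{U=0}$ over $\F((X))[\Delta]$ lifts to a basis of $M_{(\varpi)}$ over $\cO[[X]]_{(\varpi)}[\Delta]$. Its rank is $2h/|\Delta|=2[\Gamma':\Gamma_s]$. Hence $M[1/p]$ has rank two on every component.

It remains to exclude torsion. If there were any, then after enlarging $\cO$ there would be an eigenvector $f\ne0$ of $\gamma$. Choose lattices with $f_\fL\ne0$ and $(\sigma f)_{\fL'}\ne0$, and a positive power $z$ of $\gamma$ which stabilizes both. If $zf=\kappa f$, then $z(\sigma f)=\sigma\bar zf=(z\bar z)^{-k}\kappa^{-1}\sigma f$. By \eqref{eq:torus} there are integers $m,m'\ge0$ with
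$$\kappa=z^{-k}(\bar z/z)^m,\qquad(z\bar z)^{-k}\kappa^{-1}=z^{-k}(\bar z/z)^{m'}.$$
Then $(\bar z/z)^{k+m+m'}=1$. This is impossible, since $k\ge1$ and $\bar z/z$ has infinite order.

c) The automorphism $\gamma$ of $\bE$ has infinite order, so its fixed field is $\F$. If $p-1\nmid k$, the eigenspace $W$ contains no non-zero constant. So $M/\varpi M$ has no $X$-torsion and $M$ has depth two. For $p\ge5$ the ring $\Lambda$ is a product of regular local rings of dimension two, hence $M$ is free.\qed

\section{The $p$-adic periods.}\label{sec:periods}

\subsection{The functionals $\lambda_\psi$.}\label{sec:lambda}

Let $\psi$ be algebraic of type $(m,\nu)$ and level $n$. For $f\in M[1/p]$ put
$$f_\nu(b):=\sum_{z\in\Gamma/\Gamma_n}\nu(z)\,f_{z^{-1}\fL_n}(b).$$
By \eqref{eq:tree} the terms do not depend on the representatives $z\in K_p^\times$. For $m\ge0$ we define $\lambda_\psi(f):=f_\nu^{(m)}(0)$.

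Now let $1-k\le m\le-1$, and put $r:=k-2$. Write $\xi:=\rho^*\omega_Y$. The expression $f(x,\omega_Y)\,\xi^r\langle\xi,d\xi\rangle$ does not depend on $\omega_Y$. It is an analytic $1$-form with values in $\mathrm{Sym}^r\bD$. The generic fibre of $\cM$ is a union of open discs, so this form is $dG$ for an analytic function $G$ with $G(xp)=\epsilon(p)p^kG(x)$.

Let $\mathcal C$ be the finite dimensional space of locally constant functions satisfying this last condition. Put $(\cT G)(x):=\sum_{|C|=p}G(x/C)$. Then $(\cT-pa_p)G\in\mathcal C$. On $\mathcal C$ we have $\cT^2=(p+1)^2\epsilon(p)p^k$, so $\cT$ is semisimple there. Let $\mathcal C_0$ be its $pa_p$-eigenspace. We can choose $G$ with $(\cT-pa_p)G\in\mathcal C_0$. We call such a $G$ a {\it normalized primitive} of $f$. It is unique up to $\mathcal C_0$.

Give $\mathrm{Sym}^r\bD$ the pairing $\langle\alpha^r,\beta^r\rangle=\langle\alpha,\beta\rangle^r$, and put $H:=\langle G,\xi^r\rangle/r!$. This is a section of $\uo^{-r}$. Near $x_\fL$ we have $dG=f_\fL(b)(\omega+b\eta)^rdb$. Differentiating repeatedly we find
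\begin{equation}\label{eq:bol}
H_\fL^{(r-j)}=\frac1{j!}\bigl\langle G,(\omega+b\eta)^j\eta^{r-j}\bigr\rangle\quad(0\le j\le r),\qquad H_\fL^{(r+1)}=f_\fL .
\end{equation}
For $g\in D^\times$, the section attached to $gf$ is $\Nrd(g)^{1-k}gH$. We form $H_\nu$ in the same way as $f_\nu$, and we define
$$\lambda_\psi(f):=H_\nu^{(m+k-1)}(0).$$

An element of $\mathcal C_0$ is multiplied by $pa_p/(p+1)$ in passing from $\cM_i$ to $\cM_{i+1}$. By orthogonality of characters it contributes nothing to $H_\nu$, unless
\begin{equation}\label{eq:exc}
a_p^2=\epsilon(p)p^{k-2}(p+1)^2\quad\text{and}\quad\nu(z)=\Bigl(\frac{p+1}{pa_p}\Bigr)^{v_p(z\bar z)}\ \text{ for all }z.
\end{equation}
We call $\psi$ {\it admissible} if $m\ge0$, or if $1-k\le m\le-1$ and \eqref{eq:exc} fails. For admissible $\psi$ the functional $\lambda_\psi$ is well defined. It is continuous on $M$, because the $(\varpi,u)$-adic topology is finer than that of uniform convergence on closed subdiscs. By \eqref{eq:torus} we have $\lambda_\psi(zf)=\psi(z)\lambda_\psi(f)$. Therefore
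\begin{equation}\label{eq:linear}
\lambda_\psi(\mu f)=\psi(\mu)\lambda_\psi(f)\qquad(\mu\in\Lambda[1/p]).
\end{equation}

The character $\psi^c(z):=\psi(\bar z)$ has type $(-k-m,\nu^c)$. If $\psi$ is admissible with $m<0$, so is $\psi^c$. In that case $\lambda'_\psi(f):=\lambda_{\psi^c}(\sigma f)$ is a second functional satisfying \eqref{eq:linear}.

\subsection{Non-vanishing.}

We use the following result of Strauch \cite{St}. Over $\C_p$, consider the covering of the generic fibre of $\cM_i$ which trivializes $Y[p^j]$. Each of its connected components is stable under $\mathrm{SL}_2(\Z/p^j\Z)$.

\begin{lemma}\label{lemma:edge}
Let $f\in M[1/p]$ and $[\fL':\fL]=p$. If $f_{\fL'}=\kappa f_\fL$ for a constant $\kappa$, then $f$ vanishes on the disc containing $x_{\fL'}$.
\end{lemma}

\begin{proof}
Say $x_\fL\in\cM_i$. The space of pairs $(x,C)$ over $\cM_i$, with $|C|=p$, is connected. So $f(x/C,\omega_{Y/C})=\kappa f(x,\omega_Y)$ identically. Extend scalars to $\cO_{\mathcal E}$. The canonical subgroup gives $\epsilon(p)p^kVf=\kappa f$ on $\cM_i$. The other subgroups give $f=\kappa Vf$ on $\cM_{i+1}$. Let $\|f\|_i$ be the norm of $f$ on $\cM_i$. Since $V$ is an isometry,
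$$\|f\|_{i+1}=|\kappa|\,\|f\|_i=|p|^k\|f\|_{i+1}.$$
Hence $\|f\|_{i+1}=0$.
\end{proof}

\begin{proposition}\label{prop:inj}
Let $\nu$ have level $n$ and let $f\in M[1/p]$. If $f_\nu=0$, then $f$ vanishes on $\cM_n$. If moreover $p$ is ramified or $a_p\ne0$, then $f=0$.
\end{proposition}

\begin{proof}
Let $n=0$. If $p$ is inert, then $f_\nu=f_{\fL_0}$. If $p$ is ramified, then $f_\nu=f_{\fL_0}+\nu(\vartheta)f_{\vartheta^{-1}\fL_0}$, and Lemma \ref{lemma:edge} shows that both terms vanish.

Let $n\ge1$. We first show that a linear relation $\sum_\fL c_\fL f_\fL=0$ implies $\sum_\fL c_\fL f_{g\fL}=0$ for every $g\in\mathrm{SL}(\fL_{n-1})$. By \eqref{eq:tree} we may assume that all the lattices lie between $\fL_{n-1}$ and $p^{-j}\fL_{n-1}$. On the covering of $\cM_{n-1}$ which identifies $Y[p^j]$ with $p^{-j}\fL_{n-1}/\fL_{n-1}$, each $\fL$ defines a subgroup $C_\fL$. The section $\sum c_\fL f(x/C_\fL,\omega_{Y/C_\fL})$ vanishes near the tautological point above $x_{\fL_{n-1}}$. So it vanishes on the connected component of that point. By Strauch's theorem it vanishes near the translate of the point by $g$, which is the claim.

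Let $I\subset\mathrm{SL}(\fL_{n-1})$ be the stabilizer of $\fL_n$. We average the relation $f_\nu=0$ over $I$. In the tree of homothety classes of lattices, $I$ is transitive on the vertices lying at a given distance from the edge $(\fL_{n-1},\fL_n)$ and on a given side of it. We group the terms of $f_\nu$ by cosets $z_0\Gamma_{n-1}$, using representatives $z_0z$ with $z\in\fo_{n-1}^\times/\fo_n^\times$. Since $\nu$ has level $n$, we have $\sum_z\nu(z)=0$.

Suppose $z_0\notin\Gamma_{n-1}$. The lattices $(z_0z)^{-1}\fL_n$ have the same volume and are neighbours of $z_0^{-1}\fL_{n-1}$. The lattices stable under $\fo_{n-1}$ form a subtree, which contains $\fL_{n-1}$ and $z_0^{-1}\fL_{n-1}$ but neither $\fL_n$ nor these neighbours. Hence the neighbours are all at the same distance from the edge, on the side of $\fL_{n-1}$. They lie in one $I$-orbit, so the coset contributes zero to the average.

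Suppose $z_0=1$. The term $z=1$ is fixed by $I$. Each other lattice is averaged over the $p$ lattices $\fL'\ne\fL_n$ with $[\fL':\fL_{n-1}]=p$, and $\sum_{z\ne1}\nu(z)=-1$. Using \eqref{eq:tree} we obtain
$$0=f_{\fL_n}-\frac1p\bigl(pa_pf_{\fL_{n-1}}-f_{\fL_n}\bigr),\qquad\text{that is,}\qquad f_{\fL_n}=\frac{pa_p}{p+1}f_{\fL_{n-1}} .$$
By Lemma \ref{lemma:edge}, $f$ vanishes on $\cM_n$.

If $a_p\ne0$, then $f=a_p^{-1}T_pf$ also vanishes on $\cM_{n-1}$. If $p$ is ramified, then $(\vartheta f)_\nu=0$ by \eqref{eq:torus}, so $f$ also vanishes on $\cM_{n+1}$.
\end{proof}

\begin{proposition}\label{prop:nonzero}
Let $M'\subset M[1/p]$ be a subspace which is stable under an open subgroup of $D^1$ and does not vanish identically on any $\cM_i$. Let $\psi$ be admissible. Then $\lambda_\psi$ is non-zero on $M'$. If $m<0$, then $\lambda_\psi$ and $\lambda'_\psi$ are linearly independent on $M'$.
\end{proposition}

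\begin{proof}
Let $J\subset\C_p[[b]]$ be the $b$-adic closure of the $\C_p$-span of the series $f_\nu$ with $f\in M'$. It is non-zero by Proposition \ref{prop:inj}. Let $g\in D^1$ be close to $1$ and write $g^*(\omega+b\eta)=(g_1+g_2b)\omega+(g_3+g_4b)\eta$. Then
$$(gf)_\nu(b)=(g_1+g_2b)^{-k}f_\nu\Bigl(\frac{g_3+g_4b}{g_1+g_2b}\Bigr).$$
Modulo any power of $b$, this is a differentiable function of $g$ with values in the image of $J$, which is finite dimensional. Differentiating at $g=1$, we see that $J$ is stable under $\mathfrak{sl}_2$. The action is through the three operators
$$\frac d{db},\qquad 2b\frac d{db}+k,\qquad b^2\frac d{db}+kb .$$
The second has distinct eigenvalues on the monomials, so $J$ contains a monomial. The first then gives $1\in J$. The third sends $b^l$ to $(l+k)b^{l+1}$, so $J$ contains all monomials. This proves the claim for $m\ge0$.

Let $m<0$. Let $\widetilde J\subset\C_p[[b]]^2$ be the closed span of the pairs $\bigl(H_\nu,(\sigma H)_{\nu^c}\bigr)$ attached to the elements of $M'$. For the same reason it is stable under $\mathfrak{sl}_2$. On the first factor the action is as above, with $-r$ in place of $k$. On the second factor it is conjugated by $\sigma$, which changes the sign of the Cartan element. So $(b^l,0)$ has weight $2l-r$ and $(0,b^l)$ has weight $r-2l$.

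The space of weight $r+2$ is spanned by $(b^{r+1},0)$. By \eqref{eq:bol} and the case $m=0$, some element of $\widetilde J$ has a non-zero component of this weight. Hence $(b^{r+1},0)\in\widetilde J$, and applying $d/db$ gives $(b^l,0)\in\widetilde J$ for $0\le l\le r$. The same argument applied to $\sigma M'$ gives $(0,b^l)\in\widetilde J$ for $0\le l\le r$. Up to non-zero scalars, $\lambda_\psi$ is a coefficient of degree at most $r$ of the first factor, and $\lambda'_\psi$ is one of the second. So they are independent.
\end{proof}

\section{The one variable $p$-adic $L$-functions.}\label{sec:Lp}

\subsection{Definition of the $p$-adic $L$-functions.}

Using Theorem \ref{thm:M}, fix a basis $e^\sharp,e^\flat$ of $M[1/p]$ over $\Lambda[1/p]$. For $g\in\cR$ write
$$F_{gy_0}=\mu_g^\sharp\,e^\sharp+\mu_g^\flat\,e^\flat,\qquad\mu_g^\sharp,\mu_g^\flat\in\Lambda[1/p].$$

\begin{definition}\label{def:Lp}
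For $\bullet\in\{\sharp,\flat\}$, for $\chi\in\widehat\Sigma$ and for admissible $\psi$ we set
$$L_p^\bullet(F,\chi):=\sum_{g\in\cR}\chi(g)^{-1}\chi_p(\mu_g^\bullet),\qquad\Omega^\bullet(\psi):=\lambda_\psi(e^\bullet).$$
\end{definition}

These are Iwasawa functions by \eqref{eq:iwasawa}. A change of basis multiplies the pair by a matrix in $\mathrm{GL}_2(\Lambda[1/p])$. The periods involve only $M$, $\psi$ and the bases $e^\sharp,e^\flat$ and $\omega,\eta$. By \eqref{eq:linear},
\begin{equation}\label{eq:key}
\Omega^\sharp(\chi_p)L_p^\sharp(F,\chi)+\Omega^\flat(\chi_p)L_p^\flat(F,\chi)=\sum_{g\in\cR}\chi(g)^{-1}\lambda_{\chi_p}(F_{gy_0}).
\end{equation}

\subsection{Interpolation properties.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
a) For $g\in\cG$ put $\phi(g):=\chi(g)^{-1}(F_{gy_0})_{\fL_n}^{(m)}(0)$. By Lemma \ref{lemma:Fy} a) and \eqref{eq:torus}, $\phi$ is a function on $\cG/\widehat\Z^\times\fo_n^\times=\Pic(\cO_c)$, and
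$$\sum_{z\in\Gamma/\Gamma_n}\phi(gz)=\chi(g)^{-1}\lambda_{\chi_p}(F_{gy_0}).$$
The products $gz$, with $g\in\cR$ and $z\in\Gamma/\Gamma_n$, cover $\Pic(\cO_c)$ exactly $w_c$ times. By \eqref{eq:delta}, the sum of $\phi$ over $\Pic(\cO_c)$ is $c^{-m}L_\alg(F,\chi)$. Now apply \eqref{eq:key}.

b) Apply Proposition \ref{prop:nonzero} to $M'=M[1/p]$, which contains $F_{y_0}$.

c) Suppose that two pairs satisfy \eqref{eq:interp} in level $n$. Write their difference in the form \eqref{eq:iwasawa}, with coefficients $\tilde\mu_g^\bullet$ supported on the global components. Put $f_g:=\tilde\mu_g^\sharp e^\sharp+\tilde\mu_g^\flat e^\flat$. Then $\sum_g\chi(g)^{-1}\lambda_{\chi_p}(f_g)=0$ for all $\chi\in\Sigma^{(2)}$ of level $n$. Twisting $\chi$ by the characters of $\cG/\widehat\Z^\times K_p^\times$, we get $\lambda_\psi(f_g)=0$ for every $\psi$ of level $n$ with $m\ge0$ on a global component. On the other components the same holds by \eqref{eq:linear}. Letting $m$ vary we find $(f_g)_\nu=0$. By Proposition \ref{prop:inj}, $f_g=0$.

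d) In this case $M=M_0\oplus M_1$ as a $\Lambda$-module, where $M_i$ consists of the forms supported on the discs of the parity of $i$. A functional $\lambda_\psi$ of even level kills $M_1$, and one of odd level kills $M_0$. By Proposition \ref{prop:nonzero}, each $M_i[1/p]$ has positive rank on every component. So each is free of rank one. Take $e^\sharp\in M_0$ and $e^\flat\in M_1$. Uniqueness follows as in c).
\end{proof}

\begin{remark}\label{rmk:sub}
1) Let $M'\subset M[1/p]$ be a $D^1$-stable $\Lambda[1/p]$-submodule of rank two which contains all the $F_y$. In Definition \ref{def:Lp} one may use a basis of $M'$. The proofs of Theorem \ref{thm:main} a), b), c) and of Theorem \ref{thm:GZ} do not change.

2) Let $p$ be odd and $n$ large. On the characters of $\Sigma^{(2)}$ of level $n$, the function of Andreatta and Iovita takes the values $L_\alg(F,\chi)/\Omega_{p,n}^{k+2m}$, for a constant $\Omega_{p,n}$ \cite[Prop.~5.9, Prop.~6.6]{AI}. So it is the continuous extension of the right hand side of \eqref{eq:interp}, multiplied by $c^m/(w_c\Omega_{p,n}^{k+2m})$.
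\end{remark}

\subsection{Two functions are necessary.}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\mathbf e$ be the idempotent of a component which is global for $d=1$. It is then global for all $d$. Let $M_d$ be the $\Lambda[1/p]$-span of the elements $\mathbf eF_y$ with $y\in\cY_d$.

Suppose that $L$ and $\Omega$ exist for some $d$ and $n$. Absorb $w_cc^{-m}$ into $\Omega$, and write $L$ in the form \eqref{eq:iwasawa}. Twisting as above gives $\lambda_\psi(F_{gy_0})=\Omega(\psi)\psi(\mu_g)$ for all $\psi$ of level $n$ with $m\ge0$ on the component $\mathbf e$. By Proposition \ref{prop:inj} we get $\mathbf e(\mu_{g'}F_{gy_0}-\mu_gF_{g'y_0})=0$ for all $g,g'$, and also $\mathbf eF_{gy_0}=0$ whenever $\mathbf e\mu_g=0$. So $M_d$ has rank at most one. It is therefore enough to find a $d$ for which $M_d$ has rank two. Assume that there is none.

Let $\bar A$ be the special fibre of $A$, let $y=(A,t_A,\mathrm{id})$ and put $f:=F_y$. Let $\beta\in\mathrm{End}^0(\bar A)$ have norm one, be integral at $Np$ and be congruent to $1$ modulo $N$. The point $(Y_0,\beta)$ of the chart of $y$ is a lift of $\bar A$ on which $\alpha\in K$ acts by $\beta^{-1}\alpha\beta$. It defines a triple $y'\in\cY_{d(\beta)}$, for some $d(\beta)$ prime to $Np$, and $F_{y'}=\beta f$. The $\ell$-part of $d(\beta)$ is the conductor of the lattice $\beta\,T_\ell\bar A$. If $\ell$ is inert in $K$, its exponent is the distance from $T_\ell\bar A$ to $\beta\,T_\ell\bar A$ in the tree.

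Choose distinct inert primes $\ell_1,\ell_2$ not dividing $Np$. Take $\beta_i\in\mathrm{End}(\bar A)[1/\ell_i]$ as above. Then $d(\beta_1\beta_2)=d(\beta_1\beta_2^{-1})$, so our assumption gives
$$\mathbf e\beta_1\beta_2f\wedge\mathbf e\beta_1\beta_2^{-1}f=0 .$$
By strong approximation each $\beta_i$ ranges over a dense subset of $D^1$. By continuity the identity holds for all $\beta_1,\beta_2\in D^1$.

By Proposition \ref{prop:nonzero}, applied to the span of $D^1f$, there is $g_0\in D^1$ with $\mathbf eg_0f\ne0$. Taking $\beta_1=g_0g$ and $\beta_2=g$, we get $\mathbf eg_0g^2f\wedge\mathbf eg_0f=0$ for all $g\in D^1$. The squares contain an open normal subgroup $D'$ of $D^1$. Let $M'$ be the $\Lambda[1/p]$-span of $D'g_0f$. Then $\mathbf eM'$ has rank one.

Since $k\ge2$, the component $\mathbf e$ contains an admissible $\psi$ with $m=-1$. By Proposition \ref{prop:nonzero}, $\lambda_\psi$ and $\lambda'_\psi$ are independent on the linear span of $D'g_0f$, hence on $M'$. Both satisfy \eqref{eq:linear}, so $\mathbf eM'$ has rank two. This is a contradiction.
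\end{proof}

\section{Special values $L_p^\bullet(F,\chi)$, for $\chi\in\Sigma^{(1)}$.}\label{sec:special}

\subsection{The $p$-adic Gross--Zagier and Kronecker limit formulae.}

Let $F$ be a cuspform of weight $k=r+2\ge2$, or let $F=E_{2,\epsilon}$ with $\epsilon\ne1$. Let $\mathrm H$ be the de Rham cohomology of the universal elliptic curve, and let $\omega_F$ be the $1$-form with values in $\mathrm{Sym}^r\mathrm H$ attached to $F$. We choose a primitive $G_F$ of $\omega_F$ as follows.
\begin{itemize}
\item If $r>0$, it is the Coleman primitive \cite{Co2}, which is unique.
\item If $F$ is a cuspform of weight two, it is $x\mapsto\log_{\omega_F}((x)-(\infty))$.
\item If $F=E_{2,\epsilon}$, it is $\log_pu_\epsilon$. Here $u_\epsilon$ lies in the $\epsilon$-eigenspace of $\cO(Y_1(N))^\times\otimes\overline\Q$, and $\mathrm{dlog}\,u_\epsilon=\omega_F$.
\end{itemize}
In each case $G_F$ is analytic on the supersingular residue discs.

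\begin{lemma}\label{lemma:coleman}
The section $G_F$ has character $\epsilon$, and $\sum_{|C|=p}\pi_C^*\,G_F(E/C)=a_pG_F(E)$ on the supersingular residue discs.
\end{lemma}

\begin{proof}
For a cuspform of weight two this follows from the Hecke equivariance of the logarithm and the Manin--Drinfeld theorem. In the Eisenstein case, $(T_p-a_p)u_\epsilon$ has no divisor. So it is a constant of character $\epsilon\ne1$, hence trivial.

Let $r>0$. The first statement follows from uniqueness. With the operators $U$, $V$ of \cite[\S8]{AI}, the $p$-depletion
$$G_F^{[p]}=\bigl(1-p^{-1}a_pV+\epsilon(p)p^{k-3}V^2\bigr)G_F$$
is rigid analytic on a strict neighbourhood of the ordinary locus. This is the property which defines the Coleman primitive; see \cite[\S7.1]{AI}. Near the ordinary locus, the difference of the two sides of the asserted equality is
$$\bigl(pU+\epsilon(p)p^rV-a_p\bigr)G_F=pU\bigl(G_F^{[p]}\bigr).$$
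So the difference is horizontal, and it is rigid analytic on a strict neighbourhood of the ordinary locus. For $r>0$ such a section is zero (loc.~cit.). The difference is analytic on each supersingular disc and vanishes on an annulus in it. Hence it vanishes on the disc.
\end{proof}

Let $(E,t,\omega_1)$ be a CM triple, and let $\eta_1$ be the CM eigenvector with $\langle\omega_1,\eta_1\rangle=1$. For $0\le j\le r$ put
$$\delta_k^{-1-j}(F)(E,t,\omega_1):=\frac1{j!}\bigl\langle G_F(E,t),\omega_1^j\eta_1^{r-j}\bigr\rangle .$$
For $\chi\in\Sigma^{(1)}$, with $m=-1-j$, we define $P(F,\chi)$ by the right hand side of \eqref{eq:Lalg}.

\begin{proof}[Proof of Theorem \ref{thm:GZ}]
We first check that $\chi_p$ is admissible. For a cuspform, \eqref{eq:exc} contradicts Deligne's bound on $a_p$. For $E_{2,\epsilon}$ it forces $\epsilon(p)=1$ and $\chi_p=\bN_p$, which we have excluded.

In the chart of $\fa y_0$, over $\cM_i$, the map $\rho^*$ multiplies the Poincar\'e pairing by $p^id\,\bN(\fa)$. Therefore
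\begin{equation}\label{eq:G}
G:=p^id\,\bN(\fa)\,\rho^*G_F
\end{equation}
is a primitive of $F_{\fa y_0}$ in the sense of \S\ref{sec:lambda}. By Lemma \ref{lemma:coleman} it is normalized. At $x_{\fL_n}$ put $\kappa:=c\,\bN(\fa)$. Then $\rho^*\omega_1=\omega$ and $\rho^*\eta_1=\kappa\eta$, and $\rho^*$ multiplies the pairing on $\mathrm{Sym}^r$ by $\kappa^r$. So \eqref{eq:bol} gives
$$H_{\fL_n}^{(r-j)}(0)=\kappa^{1+j}\,\delta_k^{-1-j}(F)\bigl(\fa\ast(A_c,t_c,\omega_c)\bigr).$$
This is \eqref{eq:delta} for $m=-1-j$, with $H^{(m+k-1)}$ in place of the $m$-th derivative. The proof of Theorem \ref{thm:main} a) now gives the first assertion.

For $y\in\cY$ consider the point $(Y_0,\sigma)$ of the chart of $y$. As $\sigma\bar\alpha\sigma^{-1}=\alpha$, the endomorphism of its special fibre induced by $\bar\alpha\in\cO_d$ lifts, and acts on $Y_0$ as $\alpha$. We obtain a triple $y^\sigma$ for the ideal $\overline\fN$, with $F_{y^\sigma}=\sigma F_y$ and $(gy)^\sigma=\bar gy^\sigma$. Write $y_0^\sigma=g_0y_0'$, where $y_0'$ is the base point for $\overline\fN$. The first assertion and \eqref{eq:key}, applied to $\overline\fN$ and $\chi^c$, give
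$$\sum_{g\in\cR}\chi(g)^{-1}\lambda'_{\chi_p}(F_{gy_0})=\chi^c(g_0)\,w_c\,c^{k+m}P'(F,\chi).$$
Altogether,
$$\begin{pmatrix}\lambda_{\chi_p}(e^\sharp)&\lambda_{\chi_p}(e^\flat)\\ \lambda'_{\chi_p}(e^\sharp)&\lambda'_{\chi_p}(e^\flat)\end{pmatrix}
\begin{pmatrix}L_p^\sharp(F,\chi)\\L_p^\flat(F,\chi)\end{pmatrix}
=w_c\begin{pmatrix}c^{-m}P(F,\chi)\\ \chi^c(g_0)\,c^{k+m}P'(F,\chi)\end{pmatrix}.$$
The matrix is invertible by Proposition \ref{prop:nonzero}.
\end{proof}

\subsection{The Heegner point of conductor one.}

\begin{proof}[Proof of Theorem \ref{thm:heegner}]
Here $k=2$, $\epsilon=1$ and $\psi=\bN_p$. The module $M$ is free over $\Lambda$ by Theorem \ref{thm:M} c), and it contains the $F_y$. So any $\Lambda$-basis of $M$ gives integral measures. As $p$ is inert, we may take $\Nrd(\sigma)=p$. Put $x_0:=x_{\fL_0}$ and $x_1:=x_0\sigma\in\cM_1$.

Let $f\in M$ have normalized primitive $G$, and put $G^\circ:=p^{-i}G$ on $\cM_i$. Then $G^\circ(xp)=G^\circ(x)$ and $\cT G^\circ=a_pG^\circ$. The form $dG^\circ$ is the Kodaira--Spencer image of $f$. Moreover $\lambda_\psi(f)=G^\circ(x_0)$ and $\lambda'_\psi(f)=G^\circ(x_1)$. Define
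$$\ell^\sharp:=\frac{(p+1)\lambda_\psi-a_p\lambda'_\psi}{p},\qquad\ell^\flat:=\frac{(p+1)\lambda'_\psi-a_p\lambda_\psi}{p}.$$
We claim that $(\ell^\sharp,\ell^\flat)$ maps $M$ onto $\cO^2$.

The points $x_0$ and $x_1$ are defined over $W(\F)$. Choose the coordinate $u$ over $W(\F)$, vanishing at $x_0$, and write $dG^\circ=\sum_{j\ge1}c_ju^{j-1}du$ on $\cM_0$, with $c_j\in\cO$. Identify $\cM_2$ with $\cM_0$ by means of $p$. The coordinates $u_C$ of the $p+1$ points $x_1/C$ have valuation $1/(p+1)$ \cite[Lemma~3.1]{AI}, and they form a Galois stable set. Hence
$$\prod_C(1-u_CZ)=1+p\sum_{j=1}^{p+1}q_jZ^j,$$
with $q_j\in W(\F)$ and $q_{p+1}$ a unit. Taking logarithms gives $\frac1j\sum_Cu_C^j\equiv-pq_j\bmod p^2$, where $q_j=0$ for $j>p+1$. Therefore $\ell^\sharp(f)$ is integral, and
$$\ell^\sharp(f)=-\frac1p\sum_C\bigl(G^\circ(x_1/C)-G^\circ(x_0)\bigr)\equiv\sum_{j=1}^{p+1}c_jq_j\pmod p .$$
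The functional $\ell^\flat$ has the same description on $\cM_1$.

In weight two and modulo $\varpi$, the operator $U$ is the $\F$-linear Cartier operator. As $p\ge5$ we have $W^+=u\overline S$. So \eqref{eq:Theta} gives $\Theta(W^+)=U(u\overline S)=\overline S$. It follows that $M/\varpi M=\ker(\Theta|\overline S)$. The form $u^pdu$ on $\cM_0$ is exact, so it lies in $(W^+)^{U=0}$. Then $\Psi^{-1}(u^pdu)$ lies in $\ker\Theta$, and by Lemma \ref{lemma:igusa} it differs from $u^pdu$ by terms of order greater than $p$ on both discs. Its image under $(\ell^\sharp,\ell^\flat)$ is $(q_{p+1},0)$ modulo $\varpi$. Exchanging the two discs proves the claim.

The ring $\Lambda$ is semilocal, so we can choose a basis of $M$ such that $(\ell^\sharp,\ell^\flat)$ sends $e^\sharp$ to $(1,0)$ and $e^\flat$ to $(0,1)$. Then
$$L_p^\bullet(F,\bN)=\sum_{\fa\in\Pic(\cO_K)}\bN(\fa)^{-1}\ell^\bullet(F_{\fa y_0}).$$
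By \eqref{eq:G}, the function $G^\circ$ attached to $F_{\fa y_0}$ is $\bN(\fa)G_F$. As $\fa$ varies, $x_0$ runs through the Heegner points of conductor one for $\fN$, and $x_1$ runs through those for $\overline\fN$. So the corresponding sums of $\lambda_\psi$ and of $\lambda'_\psi$ are $\log(P_K)$ and $\log(\overline{P_K})$. Finally $\overline{P_K}+w_EP_K$ is a torsion point \cite[\S5]{Gr2}. Substituting in the definitions of $\ell^\sharp$ and $\ell^\flat$ gives the formula.
\end{proof}

\section{Two-variable $p$-adic $L$-functions.}\label{sec:families}

\subsection{Eigenforms on the supersingular annuli.}

For a small rational number $R>0$, let $\cA(R)$ be the locus $0<v_p(u)<R$ in the generic fibre of $\cM$. Let $S(R)$ be the Banach space of bounded sections $f$ of $\uo^k$ on $\cA(R)$ with $f(xp,\omega_Y)=\epsilon(p)f(x,\omega_Y)$. Choose $\varpi_R\in\cO$ of valuation $R$. On each annulus the unit ball of $S(R)$ is free of rank one over $\cO[[u,u']]/(uu'-\varpi_R)$. By the theory of the canonical subgroup \cite{K1}, \cite{Bu}, the maps $V\colon S(pR)\to S(R)$ and $U\colon S(R)\to S(pR)$ are bounded.

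Let $\alpha,\beta$ be the roots of $Z^2-a_pZ+\epsilon(p)p^{k-1}$. Then $T_p-a_p=(U-\alpha)(1-\beta V)$. We assume that
\begin{equation}\label{eq:slope}
v_p(\alpha)<k-1\qquad\text{and}\qquad\beta\ne p\alpha .
\end{equation}

\begin{lemma}\label{lemma:annuli}
a) The map $1-\beta V\colon M[1/p]\to S(R)^{U=\alpha}$ is an isomorphism of Banach spaces.

b) The operator $U-\alpha$ has finite dimensional cokernel on $S(R)$.
\end{lemma}

\begin{proof}
a) The map is injective, because $|\beta|<1$ and $V$ is an isometry over $\cO_{\mathcal E}$. Let $g\in S(R)^{U=\alpha}$. View $g$ as a section $g(x,C)$ on the canonical end of the annuli which classify the pairs $(x,C)$ with $|C|=p$. An iterate of the correspondence $U$ carries any closed subannulus into that end. So the formula $g=\alpha^{-j}U^jg$ extends $g$ to the whole annuli. This is Buzzard's analytic continuation \cite{Bu}.

We omit the differentials from the notation. Put $g^*(x,C):=g(x/C,Y[p]/C)$ and $f(x):=\sum_Cg^*(x,C)$. Then $f$ is analytic on the discs, and the equation $Ug=\alpha g$ gives
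$$f(x)=p\alpha\,g(x,C)+g^*(x,C),\qquad f(x/C)=p\alpha\,g^*(x,C)+p\alpha\beta\,g(x,C).$$
For $C=C_{\rm can}$ we have $f(x/C)=p\alpha\beta\,Vf$. Hence $(1-\beta V)f=(p\alpha-\beta)g$.

It remains to see that $f$ is bounded. Let $|f|_t$ be its supremum on the circle $v_p(u)=t$. For small $t$ we have $|\beta Vf|_t\le|\beta|\,|p|^{-kt}|f|_{pt}\le|f|_{pt}$. So $|f|_t\le\max(\|g\|,|f|_{pt})$, and by induction $f$ is bounded. The equation $T_pf=a_pf$ holds on $\cA(R)$, hence everywhere. Thus the map is bijective, and its inverse is bounded by the open mapping theorem.

b) Write $S(R)=S[1/p]\oplus S^-$, where $S^-$ consists of the series in negative powers of $u$. By Theorem \ref{thm:M} a), the image of $U-\alpha$ contains a subspace of finite codimension of $S[1/p]$. The restriction of polar parts from $\cA(pR)$ to $\cA(R)$ is compact. So $U$, followed by the projection to $S^-$, is compact. Hence the image of $U-\alpha$ projects onto a subspace of finite codimension of $S^-$. The two statements together give b).
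\end{proof}

\subsection{The $p$-adic $L$-functions of a Coleman family.}

We now write $k_0$ for the weight of $F$. Let $E$ be $E_{p-1}$ if $p\ge5$, $E_6$ if $p=3$ and $E_4$ if $p=2$. Let $\mathsf t$ be its weight. We describe families as in \cite{Co3}. The weight is $k_0+\mathsf tp^sw$, where $w$ lies in the open unit disc. Shrinking the disc means increasing $s$.

A {\it Coleman family} through $(1-\beta V)F$ is an overconvergent form $\mathbf F$ of weight $k_0$, tame level $N$ and character $\epsilon$, with coefficients in $\cO[[w]][1/p]$, such that
$$\mathbf F(0)=(1-\beta V)F,\qquad U\bigl((E/VE)^{p^sw}\,\mathbf F\bigr)=\boldsymbol\alpha(w)\,\mathbf F .$$
We may assume that $\boldsymbol\alpha(w)$ has constant valuation $v_p(\alpha)$. Call an integer $k\equiv k_0\bmod\mathsf tp^{s+1}$ {\it classical} if $k=k_0$ or $k>2v_p(\alpha)+2$, and put $w_k:=(k-k_0)/\mathsf tp^s$. For classical $k$, the form $\mathbf F(w_k)E^{(k-k_0)/\mathsf t}$ is the $p$-stabilization of a $T_p$-eigenform $F_k$ of level $N$, which satisfies \eqref{eq:slope}. Let $M(k)$ be the module $M$ attached to $F_k$.

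The family of characters $\chi_0\cdot(\bN^{\mathsf t})^{p^sw/2}$ specializes at $w_k$ to an element of the space $\widehat\Sigma$ of weight $k$. Using it as base point, an element of $\cO[[w]][[\cG^-]][1/p]$ specializes to an Iwasawa function in each classical weight.

\begin{theorem}\label{thm:family}
After shrinking the disc, there are elements $L_p^\sharp(\mathbf F)$ and $L_p^\flat(\mathbf F)$ of $\cO[[w]][[\cG^-]][1/p]$ with the following property. For every classical $k$, they specialize to the functions $L_p^\sharp(F_k,-)$ and $L_p^\flat(F_k,-)$ attached, as in Remark \ref{rmk:sub}, to a basis of a $D^1$-stable submodule of finite codimension in $M(k)[1/p]$. This basis depends on $\mathbf F$ only through $k_0$, $\epsilon(p)$ and $\boldsymbol\alpha$.

In particular Theorem \ref{thm:main} a), b), c) holds for every $F_k$ and in every level. So does Theorem \ref{thm:GZ} when $F_k$ is cuspidal.
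\end{theorem}

\begin{proof}
{\it The local module.} Let $\sE$ be a section of $\uo^{\mathsf t}$ on $\cM$, defined over $W(\F)$ and invariant under $p\in D^\times$, which lifts the power $\mathsf t/(p-1)$ of the Hasse invariant. For $R$ small, the functions $g\sE/\sE$ (for $g\in D^\times$), $E_y/\sE$ and $\sE/V\sE$ differ from $1$ by at most $|p|^{1/2}$ on $\cA(pR)$. For the first two this holds because the numerator is congruent to $\sE$ modulo $p$. For the third it holds by continuity, because $V\sE\equiv\sE\bmod p$ over $\cO_{\mathcal E}$. For large $s$ their $p^sw$-th powers are therefore power series in $w$ with coefficients bounded by $1$.

Let $\mathbf S$ be the module of power series in $w$ with coefficients in the unit ball of $S(R)$. It is a finite module over $\cO[[w,u,u']]$. Put
$$g\star f:=(g\sE/\sE)^{p^sw}\,gf,\qquad U_wf:=U\bigl((\sE/V\sE)^{p^sw}f\bigr).$$
These operators commute, because $U(f\cdot Vf')=f'\cdot Uf$. After twisting by the base point, $\star$ makes $\mathbf S$ a pseudocompact module over $\boldsymbol\Lambda:=\Lambda[[w]]$. Let $\mathbf M\subset\mathbf S$ be the closed submodule on which $U_w=\boldsymbol\alpha$.

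Let $\mathbf F_y$ be the pull-back of $\mathbf F$ by the chart of $y$, multiplied by $(E_y/\sE)^{p^sw}$. It lies in $\mathbf M[1/p]$. For classical $k$ we specialize at $w_k$, multiply by $\sE^{(k-k_0)/\mathsf t}$ and apply Lemma \ref{lemma:annuli} a). This gives a $D^\times$-equivariant map $\mathbf M[1/p]\to M(k)[1/p]$ which sends $\mathbf F_y$ to $(F_k)_y$. Let $M'(k)$ be its image.

{\it Finite generation.} The module $\mathbf M/w\mathbf M$ embeds in the unit ball of $S(R)^{U=\alpha}$. By Lemma \ref{lemma:annuli} a) and Theorem \ref{thm:M}, it is finitely generated over $\Lambda$. By the topological Nakayama lemma, $\mathbf M$ is finitely generated over $\boldsymbol\Lambda$.

{\it Finite codimension.} By Lemma \ref{lemma:annuli} b) there is a finite dimensional $B\subset S(R)$ such that
$$\Phi_w(f,f'):=(U_w-\boldsymbol\alpha)f+f'$$
maps $S(R)\oplus B$ onto $S(R)$ at $w=0$. The coefficient field is discretely valued, so $\Phi_0$ has a bounded right inverse $\varsigma$. For $s$ large, $\Phi_w\varsigma-1$ is $w$ times a power series with coefficients of norm at most $1$. Then $\Phi_w$ has the right inverse $\varsigma(\Phi_w\varsigma)^{-1}$. Consequently every element of $\ker\Phi_{w_k}$ lifts to $\ker\Phi_w$.

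Let $\mathbf B\subset B\otimes\cO[[w]]$ be the second projection of $\ker\Phi_w$. It is finitely generated over $\cO[[w]][1/p]$. Lift each element $(f,0)$ of $\ker\Phi_{w_k}$, linearly in $f$, to $(\tilde f,\tilde f')\in\ker\Phi_w$. The condition $\tilde f'\in(w-w_k)\mathbf B$ defines a subspace of finite codimension. When it holds, we can subtract an element of $(w-w_k)\ker\Phi_w$ so as to make $\tilde f'=0$, and then $\tilde f\in\mathbf M[1/p]$. Hence $M'(k)$ has finite codimension in $M(k)[1/p]$. In particular it is free of rank two over $\Lambda[1/p]$.

{\it A basis.} Choose $\mathbf e^\sharp,\mathbf e^\flat\in\mathbf M$ which lift a basis of $M'(k_0)=(\mathbf M/w\mathbf M)[1/p]$. Let $\mathbf C$ be the quotient of $\mathbf M$ by their span. It is finitely generated, and a power of $p$ maps it into $w\mathbf C$. By the determinant trick it is killed by an element $p^a+w\mu$ with $\mu\in\boldsymbol\Lambda$. After replacing $w$ by $p^aw$, this element becomes $p^a$ times a unit.

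On this smaller disc, $\mathbf e^\sharp$ and $\mathbf e^\flat$ therefore specialize to generators of each $M'(k)$, hence to a basis. We can also write $\mathbf F_{gy_0}=\boldsymbol\mu_g^\sharp\mathbf e^\sharp+\boldsymbol\mu_g^\flat\mathbf e^\flat$, with coefficients in $\boldsymbol\Lambda[1/p]$. The formula of Definition \ref{def:Lp}, applied to these coefficients, gives the required elements.
\end{proof}

\end{document}
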